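\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}

\title{Coalescence and branching for fractional stochastic differential
equations below the Catellier--Gubinelli threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A stochastic differential equation with additive fractional noise of Hurst
parameter \(H>1/2\) generates a flow of diffeomorphisms if its drift is
H\"older continuous of order \(\alpha>1-1/(2H)\). In dimension one,
uniqueness from a fixed initial point persists below this exponent. We prove
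that the exponent nevertheless marks a phase transition. For every
\(0<\alpha<1-1/(2H)\), and every time-independent drift in an explicit open
and dense subset of \(\mathcal C^\alpha(\R)\), almost surely the solution map
is a step function at all positive times, and uniqueness fails on a countable
dense set of initial points. The number of steps per unit length at a small
time \(t\) is of order \(t^{-1/\kappa}\), where \(\kappa=2-2\alpha-1/H\). In
particular, an arbitrarily weak additive noise can destroy a \(C^1\) flow and
instantly turn every transported density into point masses. The proof
combines monotonicity and Gaussian integration by parts to compare the
distance between two solutions with a martingale, and then shows that this
martingale is absorbed at zero.
\end{abstract}

\section{Introduction}

This paper concerns the scalar equation
\begin{equation}\label{eq:sde}
X_t=x+\int_s^t b(X_r)\,dr+B^H_t-B^H_s,\qquad t\ge s,
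\end{equation}
in which \(b\) is bounded and \(\alpha\)-H\"older continuous and \(B^H\) is a
fractional Brownian motion of Hurst parameter \(H\in(1/2,1)\). Regularization
by noise can mean two things for such an equation. The weaker statement is
that, for each initial point, the solution is almost surely unique. The
stronger statement is that, almost surely, the solution is unique for all
initial points, and that the solutions form a flow of homeomorphisms. It is
the flow that underlies the applications to transport equations
\cite{FGP,FF}.

For Brownian noise the subject goes back to Zvonkin \cite{Zvonkin}, and Davie
\cite{Davie} proved uniqueness for almost every individual path of the noise.
For \(H>1/2\), Nualart and Ouknine \cite{NO} obtained strong well-posedness
when
\begin{equation}\label{eq:CG}
\alpha>1-\frac1{2H}.
\end{equation}
Catellier and Gubinelli \cite{CG} proved path-by-path uniqueness under
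\eqref{eq:CG} in every dimension and for every \(H\in(0,1)\). Galeati and
Gerencs\'er \cite{GG} showed that \eqref{eq:CG} also gives uniqueness for all
initial points simultaneously, together with a flow of diffeomorphisms.
Scaling, however, only suggests the condition \(\alpha>1-1/H\), which every
bounded drift satisfies. It is therefore natural to ask what happens between
the two exponents.

In higher dimensions, Hess-Childs and Rowan \cite{HCR} constructed
time-dependent drifts below the threshold \eqref{eq:CG} for which pathwise
uniqueness fails. In dimension one the results point the other way.
Butkovsky and Mytnik \cite{BM} proved strong uniqueness beyond \eqref{eq:CG}
for \(H\le1/2\). S\"onmez and Mishura \cite{SM} proved pathwise uniqueness for
the sign drift and all \(H>1/2\). Strong uniqueness for bounded drifts is
obtained in \cite{WeakRates} for \(H<(1+\sqrt5)/4\); see also \cite{WeakUniq}
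for weak uniqueness when \(H>1/2\). These theorems concern a fixed initial
point. They leave open whether \eqref{eq:CG} has any significance on the
line.

We show that it is the threshold for the stronger form of regularization, and
we describe the dynamics below it. Let \(0<\alpha<1-1/(2H)\), and suppose that
the oscillation of \(b\) on each short interval \(I\) is comparable to
\(|I|^\alpha\). This holds on an open and dense set of \(\alpha\)-H\"older
drifts. Then, almost surely, after any positive time the line has been cut
into a locally finite family of intervals, each of which has collapsed to a
point. From each endpoint of these intervals there are several solutions. We
also determine the order of the number of intervals. If \(\inf b>0\), the
equation without noise has a flow of \(C^1\) diffeomorphisms. Thus branching,
which the noise removes in \cite{SM}, is here created by the noise.

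Similar pictures are known in Markovian models: Harris flows and the
compressible Kraichnan model \cite{Harris,GV,LJR}, where the noise is itself
rough in space, and skew Brownian motion \cite{BBKM,BK}, where the drift is a
Dirac mass. In \eqref{eq:sde} the noise is a rigid translation and the drift is
a fixed continuous function. The distance between two solutions is
continuously differentiable and is not a Markov process, so the diffusion
arguments used for those models do not apply. Our proof compares this distance
with a martingale and estimates its fluctuations directly.

Section~\ref{sec:main} contains the statements and an outline of the argument.
All proofs are given in Section~\ref{sec:proof}.

\section{Coalescence and branching of the solutions}\label{sec:main}

Let \(W\) be a two-sided Brownian motion, and let \((\F_t)\) be the usual
augmentation of the filtration generated by its increments up to time \(t\).
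We use the representation
\[
B^H_t=c_H\int_{-\infty}^t
\bigl[(t-r)^{H-1/2}-(-r)_+^{H-1/2}\bigr]\,dW_r,\qquad t\ge0,
\]
normalized so that \(\E|B^H_t-B^H_s|^2=|t-s|^{2H}\). For a given path of
\(B^H\), a \emph{solution from \((s,x)\)} is any continuous function on
\([s,\infty)\) satisfying \eqref{eq:sde}. No adaptedness is required. Solutions
exist by Peano's theorem.

For \(\alpha\in(0,1)\), let \(\mathcal C^\alpha\) be the space of bounded
\(\alpha\)-H\"older functions on \(\R\), with norm
\(\|b\|_\infty+[b]_\alpha\). Let \(\mathcal R^\alpha\) be the set of
\(b\in\mathcal C^\alpha\) for which there is \(c_b>0\) such that
\begin{equation}\label{eq:rough}
\osc_I b:=\sup_I b-\inf_I b\ \ge\ c_b|I|^\alpha
\qquad\text{for all intervals $I$ with }|I|\le1.
\end{equation}
This is a standard irregularity condition; see, for instance, \cite{CN}. The
set \(\mathcal R^\alpha\) is open and dense in \(\mathcal C^\alpha\) and
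contains the Takagi function
\(\sum_{k\ge0}2^{-k\alpha}\operatorname{dist}(2^kx,\mathbb Z)\)
(Lemma~\ref{lem:generic}). It also contains the Weierstrass function
\(\sum_{k\ge1}\lambda^{-k\alpha}\sin(\lambda^kx)\) for large \(\lambda\)
\cite[Chapter~11]{Falconer}.

For \(0\le s<t\), define the random set of branching points and its counting
function by
\[
S_{s,t}:=\{x\in\R:\text{ two solutions from $(s,x)$ differ at time }t\},
\qquad
N_t:=\#\bigl(S_{0,t}\cap[0,1]\bigr).
\]
Our main result is the following.

\begin{theorem}\label{thm:main}
Let \(H\in(1/2,1)\), \(0<\alpha<1-1/(2H)\) and \(b\in\mathcal R^\alpha\). Put
\[
\kappa:=2-2\alpha-\frac1H\in(0,1).
\]
Almost surely, statements {\rm(i)} and {\rm(ii)} hold simultaneously for all
\(0\le s<t\).
\begin{enumerate}
\item[\rm(i)] The set \(S_{s,t}\) is locally finite. All solutions that start
at time \(s\) in the same component of \(\R\setminus S_{s,t}\) coincide on
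\([t,\infty)\).
\item[\rm(ii)] The set of \(x\) for which there is more than one solution from
\((s,x)\) is countable and dense in \(\R\).
\end{enumerate}
Moreover, the number of branching points has the following order.
\begin{enumerate}
\item[\rm(iii)] There are \(C,t_0>0\) such that, for \(0<t\le t_0\) and
\(1\le\lambda\le t^{-1/\kappa}\),
\[
\Pp\bigl(\lambda^{-1}t^{-1/\kappa}\le N_t\le\lambda t^{-1/\kappa}\bigr)
\ge1-C\lambda^{-\kappa}.
\]
Almost surely, \(\log N_t/\log(1/t)\to1/\kappa\) as \(t\downarrow0\).
\end{enumerate}
\end{theorem}

Any fixed initial point is almost surely not a branching point
(Lemma~\ref{lem:unique}), so the theorem is consistent with the results
quoted above. It also applies with \(\varepsilon B^H\) in place of \(B^H\) for
every \(\varepsilon>0\), because \(X/\varepsilon\) then solves \eqref{eq:sde}
with the drift \(\varepsilon^{-1}b(\varepsilon\,\cdot)\in\mathcal R^\alpha\).

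Together with \cite{GG}, the theorem identifies the threshold for
time-independent drifts in every dimension.

\begin{corollary}\label{cor:threshold}
Let \(d\ge1\), \(H\in(1/2,1)\) and \(\alpha\in(0,1)\), with
\(\alpha\ne1-1/(2H)\). Consider \eqref{eq:sde} in \(\R^d\), driven by \(d\)
independent fractional Brownian motions. The following are equivalent:
\begin{enumerate}
\item[\rm(a)] \(\alpha>1-1/(2H)\);
\item[\rm(b)] for every bounded \(\alpha\)-H\"older \(b:\R^d\to\R^d\), almost
surely there is exactly one solution from \((0,x)\) for all \(x\in\R^d\);
\item[\rm(c)] for every such \(b\), almost surely there is a flow of
homeomorphisms consisting of solutions.
\end{enumerate}
\end{corollary}

Next, consider the continuity equation
\begin{equation}\label{eq:continuity}
\partial_t\mu+\partial_x\bigl((b+\dot B^H)\mu\bigr)=0.
\end{equation}
By a solution we mean a weakly continuous family of probability measures
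\(\mu_t\) whose translates \(\nu_t=\mu_t(\,\cdot+B^H_t)\) satisfy
\(\partial_t\nu+\partial_x(b(x+B^H_t)\nu)=0\) in the sense of distributions.

\begin{corollary}\label{cor:continuity}
Under the assumptions of Theorem~\ref{thm:main}, the following holds almost
surely. For every atomless probability measure \(\mu_0\) with compact support,
\eqref{eq:continuity} has exactly one solution, and \(\mu_t\) is a finite sum
of point masses for every \(t>0\).
\end{corollary}

Adding a constant to \(b\) preserves \eqref{eq:rough}, so we may take
\(\inf b>0\). Without noise the flow is then \(x\mapsto F^{-1}(F(x)+t)\), where
\(F'=1/b\), and bounded densities remain bounded. In this case the
concentration in Corollary~\ref{cor:continuity} is caused by the noise.

We do not treat the endpoint \(\alpha=1-1/(2H)\). Nor do we treat
\(H\le1/2\), where the drifts below the threshold are distributions.

\subsection{Idea behind the proof}

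Let \(D_t\) be the distance between two solutions, and put
\[
\gamma:=1-H+\alpha H .
\]
The assumption \(\alpha<1-1/(2H)\) is equivalent to \(\gamma<1/2\), and
\(\kappa=(1-2\gamma)/H\).

The first step is the estimate
\begin{equation}\label{eq:idea}
\bigl|\E[D_t\mid\F_s]-D_s\bigr|\le C(t-s)^\gamma D_s ,
\end{equation}
whose right-hand side is linear in \(D_s\) although \(b\) is not Lipschitz. We
regard a displacement of the initial point as a displacement of the noise, and
split it into pieces living on dyadic time scales. Each piece corresponds to
one Gaussian coordinate, whose influence we control by monotonicity. Isolating
a Gaussian coordinate and using monotonicity is the idea we take from
\cite{SM}. By \eqref{eq:idea}, on a short interval \([0,T]\) the process
\(D_s\) is comparable to the nonnegative martingale \(\E[D_T\mid\F_s]\).

The second step shows that \(D\) moves. Heuristically, suppose that
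\(D\approx\delta\). The noise needs time \(\tau=\delta^{1/H}\) to travel a
distance \(\delta\), and in this time \(D\) changes by about
\(\tau\delta^\alpha=\tau^\gamma\delta\). Over \(n\) such periods, the
fluctuation of \(D\) and the change of its mean should therefore have sizes
\[
n^{1/2}\tau^\gamma\delta
\qquad\text{and at most}\qquad
n^\gamma\tau^\gamma\delta ,
\]
respectively. The first dominates exactly when \(\gamma<1/2\). It reaches the
size \(\delta\) after a time \(\tau^{1-2\gamma}=\delta^\kappa\). To prove the
lower bound on the fluctuation, we split off from the noise a sum of
independent random bumps, one for each period.

In the last step we observe the martingale at successive times separated by
about \(D^\kappa\). At each step it changes by a fixed proportion with a fixed
probability, so its \(\kappa\)-th power decays geometrically in mean. The
lengths of the steps are then summable, and the two solutions meet. This
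gives, outside an exceptional event for the noise, the bound
\[
\Pp(D_t>0)\le CD_0\,t^{-1/\kappa}.
\]
Since the bound is linear in \(D_0\), it can be summed over arbitrarily fine
partitions of \([0,1]\), and only finitely many gaps survive.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We work under the assumptions of the theorem. Unless stated otherwise,
positive constants \(c,C\) depend only on \(H,\alpha,b\) and may change from
line to line. We write \(\|\cdot\|_p\) for the norm of \(L^p(\Omega)\) and
\(\E_s\) for conditional expectation given \(\F_s\). For \(m,a,\theta\ge0\) we
shall use
\begin{equation}\label{eq:elementary}
m\le a+\theta m^\alpha
\quad\Longrightarrow\quad
m\le2a+(2\theta)^{1/(1-\alpha)},
\end{equation}
together with the inequality \(1/(1-\alpha)\ge1+\alpha H\).

Integration by parts gives, almost surely for all \(s,u\ge0\),
\[
B^H_{s+u}-B^H_s=f^s(u)+R^s_u,
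\]
where, with \(c_H'=(H-\frac12)c_H\),
\begin{align}
f^s(u)&=c_H'\int_{-\infty}^s
\bigl[(s+u-r)^{H-3/2}-(s-r)^{H-3/2}\bigr](W_r-W_s)\,dr,\label{eq:past}\\
R^s_u&=c_H'\int_0^u(u-r)^{H-3/2}(W_{s+r}-W_s)\,dr.\notag
\end{align}
For a bounded stopping time \(\sigma\), the path \(f^\sigma\) is
\(\F_\sigma\)-measurable. The process \(R^\sigma\) is independent of
\(\F_\sigma\) and has the law of the Riemann--Liouville process
\[
R_t:=R^0_t=c_H\int_0^t(t-r)^{H-1/2}\,dW_r .
\]
We therefore first study the equation
\begin{equation}\label{eq:frozen}
X_t=x+\int_0^tb(X_r)\,dr+Z_t,\qquad Z=f+R,
\end{equation}
where \(f\) is a deterministic continuous path with \(f(0)=0\). The increments
of \(Z\) after time \(\sigma\) are again the sum of an
\(\F_\sigma\)-measurable path and \(R^\sigma\). Hence a statement about
\eqref{eq:frozen} that is uniform in \(f\) and \(x\) can be applied
conditionally on \(\F_\sigma\), both to \eqref{eq:frozen} and to
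\eqref{eq:sde}.

The process \(R\) is \(H\)-self-similar and satisfies
\(\E|R_t-R_s|^2\le|t-s|^{2H}\). Let \([w]_{(j)}\) denote the
\(\frac12\)-H\"older seminorm of a path \(w\) on \([j,j+1]\). Since \(H>1/2\),
Kolmogorov's criterion gives a constant \(K_H\) such that every continuous
centered Gaussian process \(G\) satisfies
\begin{equation}\label{eq:kolmogorov}
\E|G_t-G_s|^2\le|t-s|^{2H}\ \text{ for all }s,t
\quad\Longrightarrow\quad
\E[G]_{(j)}\le K_H\ \text{ for all }j.
\end{equation}

We also need some Cameron--Martin directions of \(R\). Suppose that
\(h(0)=0\) and \(h'\in C_c^\infty(0,\infty)\). By the Beta integral,
\[
h(t)=c_H\int_0^t(t-r)^{H-1/2}\psi(r)\,dr,
\qquad\text{where}\quad
\psi(r)=c\int_0^r(r-u)^{1/2-H}h''(u)\,du
\]
for a suitable constant \(c\). Put \(\xi(h)=\int_0^\infty\psi\,dW\). Then,
using Plancherel's theorem for the second identity,
\begin{equation}\label{eq:CM}
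\E[\xi(h)R_t]=h(t),
\qquad
\|\xi(h)\|_2^2=\int_0^\infty\psi^2
=C\int_\R|\omega|^{2H-1}|\widehat{h'}(\omega)|^2\,d\omega .
\end{equation}

Let \(X_t(x)\) be the maximal solution of \eqref{eq:frozen}. It is a Borel
function of \(x\) and \(Z|_{[0,t]}\). For \(\varepsilon>0\), let
\(b_\varepsilon\) be a mollification of \(b\) with
\[
\|b_\varepsilon-b\|_\infty\le\varepsilon,\qquad
\|b_\varepsilon\|_\infty\le\|b\|_\infty,\qquad
[b_\varepsilon]_\alpha\le[b]_\alpha .
\]
Write \(X^\varepsilon[w]\) for the solution from \(x\) with drift
\(b_\varepsilon\) and driving path \(w\). The first lemma is a preliminary
one. It combines comparison with a change of measure, in the spirit of
\cite{NO}.

\begin{lemma}\label{lem:unique}
For fixed \(f\) and \(x\), almost surely \(X(x)\) is the only solution of
\eqref{eq:frozen}. Moreover, \(X^\varepsilon_t[Z]\to X_t(x)\) in \(L^1\) for
every \(t\).
\end{lemma}

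\begin{proof}
Let \(\iota(t)=t\). Since \(b_\varepsilon\) is Lipschitz and
\(b_\varepsilon-\varepsilon\le b\le b_\varepsilon+\varepsilon\), every solution
of \eqref{eq:frozen} lies between \(X^\varepsilon[Z-\varepsilon\iota]\) and
\(X^\varepsilon[Z+\varepsilon\iota]\). So does \(X^\varepsilon[Z]\).

We have \(t=c\int_0^t(t-r)^{H-1/2}r^{1/2-H}\,dr\), and \(r^{1/2-H}\) is square
integrable on bounded intervals. By the Cameron--Martin theorem, the laws of
\(Z\pm\varepsilon\iota\) on \([0,t]\) are at total variation distance
\(O(\varepsilon)\). The functional \(w\mapsto X^\varepsilon_t[w]-x-w_t\) is
bounded by \(t\|b\|_\infty\). Therefore
\[
\E\bigl[X^\varepsilon_t[Z+\varepsilon\iota]
-X^\varepsilon_t[Z-\varepsilon\iota]\bigr]=O(\varepsilon).
\]
This proves the convergence. It also shows that the maximal and minimal
solutions almost surely agree at all rational times, and hence at all times.
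\end{proof}

Solutions can be concatenated. Consequently,
\begin{equation}\label{eq:glue}
\begin{gathered}
\text{if the solution from \((0,x)\) is unique, then any solution}\\
\text{that meets it coincides with it from then on.}
\end{gathered}
\end{equation}
For \(x<y\), put \(D_t=X_t(y)-X_t(x)\ge0\). Almost surely, \(D\) stays at zero
once it has reached zero.

We now prove \eqref{eq:idea}. Replacing the drift by a deterministic one on a
short interval, as we do below, is related to the method of Fournier and
Printems \cite{FP}.

\begin{lemma}\label{lem:mean}
Uniformly in \(f\), in \(x<y\) and in \(t\in[0,1]\),
\[
|\E D_t-D_0|\le Ct^\gamma D_0 .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:unique}, it suffices to prove
\begin{equation}\label{eq:derivative}
|\E\,\partial_xX_t(x)-1|\le Ct^\gamma
\end{equation}
for the drift \(b_\varepsilon\), with \(C\) independent of \(\varepsilon\). In
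this proof we write \(b\) for \(b_\varepsilon\) and denote the flow by
\(\phi_{s,t}\). Since \(\partial_xX_t=\exp\int_0^tb'(X_r)\,dr\), the quantity
\[
\Lambda:=\sup_{f,\;x,\;t\le1}\E\,\partial_xX_t(x)
\]
is finite. The derivative is positive, so for \(s\le t\le1\) and
\(\F_s\)-measurable \(a,a'\),
\begin{equation}\label{eq:Lambda}
\E_s|\phi_{s,t}(a)-\phi_{s,t}(a')|\le\Lambda|a-a'| .
\end{equation}

Let \(z\) be the deterministic solution from \(x\) driven by \(f\) alone, and
put \(e_r=X_r-z_r-R_r\). Then
\(|e_r|\le[b]_\alpha\int_0^r(|e_u|^\alpha+|R_u|^\alpha)\,du\). By
\eqref{eq:elementary} and self-similarity,
\begin{equation}\label{eq:e}
\|e_r\|_2\le Cr^{1+\alpha H},\qquad r\le1.
\end{equation}

Fix a nondecreasing function \(\chi\) with \(\chi(0)=0\), \(\chi=1\) on
\([1,\infty)\) and \(\chi'\in C_c^\infty(0,1)\). Put \(t_k=2^{-k}t\),
\(\chi_k=\chi(\cdot/t_k)\) and \(\xi_k=\xi(\chi_k)\). By \eqref{eq:CM},
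\(\|\xi_k\|_2=Ct_k^{-H}\). Differentiating the Cameron--Martin formula in the
direction \(\chi_k\) gives
\[
\E[X_t\xi_k]
=\E\int_0^t\exp\Bigl(\int_r^tb'(X_u)\,du\Bigr)\chi_k'(r)\,dr .
\]
As \(k\to\infty\), the right-hand side tends to \(\E\,\partial_xX_t\). Hence
\begin{equation}\label{eq:telescope}
\E\,\partial_xX_t=\E[X_t\xi_0]+\sum_{k\ge0}\E[X_t(\xi_{k+1}-\xi_k)].
\end{equation}
By \eqref{eq:CM} and \eqref{eq:e}, the first term equals
\(1+\E[e_t\xi_0]=1+O(t^\gamma)\).

The function \(\chi_{k+1}-\chi_k\) vanishes on \([t_k,\infty)\). By
\eqref{eq:CM}, the Gaussian variable \(\xi_{k+1}-\xi_k\) is therefore
independent of \((R_r)_{r\ge t_k}\), and thus of
\(\phi_{t_k,t}(z_{t_k}+R_{t_k})\). In the \(k\)-th term of
\eqref{eq:telescope} we may consequently replace \(X_t\) by
\[
\Delta_k:=\phi_{t_k,t}(X_{t_k})-\phi_{t_k,t}(z_{t_k}+R_{t_k}).
\]
The two starting points differ by \(e_{t_k}\). From \eqref{eq:Lambda} and
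\eqref{eq:e} we get \(\|\Delta_k\|_1\le C\Lambda t_k^{1+\alpha H}\). From
\eqref{eq:elementary} we get
\(|\Delta_k|\le2|e_{t_k}|+Ct^{1/(1-\alpha)}\), so that
\(\|\Delta_k\|_2\le Ct^{1+\alpha H}\). With \(\vartheta=(1-H)/2\), H\"older's
inequality yields
\begin{align*}
|\E[\Delta_k(\xi_{k+1}-\xi_k)]|
&\le\|\Delta_k\|_1^{1-\vartheta}\,\|\Delta_k\|_2^{\vartheta}\,
\|\xi_{k+1}-\xi_k\|_{2/\vartheta}\\
&\le C\Lambda^{1-\vartheta}\,t^\gamma\,
2^{-k[(1+\alpha H)(1-\vartheta)-H]} .
\end{align*}
The exponent in brackets is positive. Summing over \(k\), we obtain
\[
|\E\,\partial_xX_t-1|\le Ct^\gamma(1+\Lambda^{1-\vartheta}).
\]
In particular, \(\Lambda\le C(1+\Lambda^{1-\vartheta})\). Since \(\Lambda\) is
finite, this gives \(\Lambda\le C\), and \eqref{eq:derivative} follows.
\end{proof}

We turn to the fluctuations of \(D\). Put \(\delta=D_0\in(0,1]\) and
\(\tau=\delta^{1/H}\), so that
\begin{equation}\label{eq:scales}
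\tau^{\gamma-1/2}=\tau^{1/2}\delta^{\alpha-1}=\delta^{-\kappa/2}.
\end{equation}
Given \(t>0\), let \(\Pi_k\) be the partition of \([0,t]\) into intervals of
length \(t_k=2^{-k}t\). Then
\begin{equation}\label{eq:doob}
D_t-\delta=A_k+Y_k,\qquad
A_k=\sum_{[u,v]\in\Pi_k}\E_u(D_v-D_u),\qquad
Y_k=\sum_{[u,v]\in\Pi_k}(D_v-\E_uD_v).
\end{equation}
We estimate \(A_k\) by the dyadic argument familiar from stochastic sewing
\cite{Le} and from martingale approximation \cite{MW}.

\begin{lemma}\label{lem:upper}
There are \(c_1\in(0,1/2]\) and \(C\) such that, for all \(f\), all
\(\delta\le1\), all \(t\le c_1\delta^\kappa\) and all \(k\ge0\),
\[
\|D_t-\delta\|_4\le C\delta\,(t/\delta^\kappa)^{1/2}\le\delta/4,
\qquad
\|A_k\|_4\le C\delta\,t^{1/2}t_k^{\gamma-1/2}.
\]
\end{lemma}

\begin{proof}
Let \(Q=\sup\{\|D_u\|_4:u\le c_1\delta^\kappa\}\), where \(c_1\le1/2\) will be
chosen at the end. Then \(\delta\le Q<\infty\). For martingale differences
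\(d_i\), Burkholder's inequality gives
\(\|\sum d_i\|_4^2\le C\sum\|d_i\|_4^2\). If \(m\) denotes the midpoint of
\([u,v]\), then
\[
A_{k+1}-A_k=\sum_{[u,v]\in\Pi_k}(\E_m-\E_u)(D_v-D_m)
\]
is a sum of martingale differences. By Lemma~\ref{lem:mean}, applied
conditionally, \(|\E_m(D_v-D_m)|\le Ct_k^\gamma D_m\). Hence
\[
\|A_{k+1}-A_k\|_4\le CQ\,2^{k/2}t_k^\gamma=CQ\,t^{1/2}t_k^{\gamma-1/2}.
\]
Also \(|A_0|\le Ct^\gamma\delta\). Since \(\gamma<1/2\), summation gives
\begin{equation}\label{eq:Ak}
\|A_k\|_4\le CQ\,t^{1/2}t_k^{\gamma-1/2}.
\end{equation}

Next, \(|\dot D|\le[b]_\alpha D^\alpha\). For \(0\le v-u\le\tau\),
\eqref{eq:elementary} therefore gives
\(|D_v-D_u|\le C(v-u)(D_u^\alpha+\delta^\alpha)\). Using
\(Q^\alpha\le Q\delta^{\alpha-1}\) and \eqref{eq:scales}, we obtain, for such
\(u,v\in[0,t]\),
\begin{equation}\label{eq:micro}
\|D_v-D_u\|_4\le CQ\,(v-u)^{1/2}\delta^{-\kappa/2}.
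\end{equation}
We claim that
\[
\|D_t-\delta\|_4\le CQ\,(t/\delta^\kappa)^{1/2}.
\]
For \(t\le\tau\) this is \eqref{eq:micro}. For \(t>\tau\), choose \(k\) with
\(t_k\in(\tau/2,\tau]\). Bound \(A_k\) by \eqref{eq:Ak} and \eqref{eq:scales},
and bound \(Y_k\) by Burkholder's inequality and \eqref{eq:micro}. This proves
the claim.

It follows that \(Q\le\delta+C\sqrt{c_1}\,Q\), with \(C\) independent of
\(c_1\). For small \(c_1\) we get \(Q\le2\delta\), and all the assertions
follow.
\end{proof}

For the matching lower bound we need an estimate on additive functionals of
\(R\). For \(L\ge1\), let \(\mathcal G_L\) be the set of functions
\(g:\R\to\R\) such that
\[
\|g\|_\infty\le L,\qquad[g]_\alpha\le L,\qquad
\osc_{[a,a+L]}g\ge1/L\quad\text{for all }a\in\R .
\]

\begin{lemma}\label{lem:variance}
For each \(L\ge1\) there is \(c_L>0\) with the following property. Let
\(g\in\mathcal G_L\), let \(n\ge1\) be an integer, let \(m\ge n\), and let
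\(\varphi\) be a deterministic continuous path. Then
\[
\Var\int_0^m g(\varphi_r+R_r)\,dr
\ \ge\ c_L\,\#\{0\le j<n:[\varphi]_{(j)}\le L\}.
\]
\end{lemma}

\begin{proof}
Choose \(v_i\in C_c^\infty(0,1)\), \(i\ge1\), whose linear span is dense in
\(L^2(0,1)\) and for which
\(\eta:=\sum_i(\|v_i'\|_{L^2}^2+\|v_i''\|_{L^2}^2)\) is small. With independent
standard normal variables \(\zeta_i\), the series \(V=\sum_i\zeta_iv_i\)
defines a continuous process that vanishes outside \((0,1)\). Its law has full
support in \(L^2(0,1)\). Let \(V^0,\dots,V^{n-1}\) be independent copies of
\(V\), and put
\[
U=\sum_{j<n}V^j(\cdot-j),\qquad v_{ij}=v_i(\cdot-j).
\]

We first show that the covariance of \(R\) dominates that of \(U\). Let
\(h=\sum a_{ij}v_{ij}\) be a finite sum with \(\sum a_{ij}^2\le1\). Terms with
different \(j\) have disjoint supports. By \eqref{eq:CM} and the
Cauchy--Schwarz inequality,
\[
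\|\xi(h)\|_2^2\le C\bigl(\|h'\|_{L^2}^2+\|h''\|_{L^2}^2\bigr)\le C\eta\le1,
\]
provided that \(\eta\) is small, depending only on \(H\). If \(\ell\) is a
finite linear combination of point evaluations, then
\(\ell(h)=\E[\ell(R)\xi(h)]\), so \(\ell(h)^2\le\Var\ell(R)\). Taking the
supremum over \((a_{ij})\) gives
\[
\Var\ell(U)=\sum_{i,j}\ell(v_{ij})^2\le\Var\ell(R).
\]
Thus \(R\) has the law of \(R^*+U\), where \(R^*\) is a centered Gaussian
process independent of \(U\). We have
\(\E|R^*_t-R^*_s|^2\le|t-s|^{2H}\), so we may take \(R^*\) continuous, and
\eqref{eq:kolmogorov} applies to it.

For \(w\in C[0,1]\), define
\[
\Psi(g,w)=\Var\int_0^1g(w_r+V_r)\,dr .
\]
Conditionally on \(R^*\), the integrals of \(g(\varphi+R^*+U)\) over the
intervals \([j,j+1]\), \(j<n\), are independent, and the integral over
\([n,m]\) is constant. Hence
\begin{equation}\label{eq:sumPsi}
\Var\int_0^m g(\varphi_r+R_r)\,dr
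\ \ge\ \sum_{j<n}\E\,\Psi\bigl(g,(\varphi+R^*)(j+\cdot)\bigr).
\end{equation}

We claim that \(\Psi(g,w)>0\) for all \(g\in\mathcal G_L\) and all \(w\).
Otherwise the map \(v\mapsto\int_0^1g(w_r+v_r)\,dr\), which is continuous on
\(L^2(0,1)\), is constant on the support of \(V\), and hence on all of
\(L^2(0,1)\). Taking \(v=a-w\) with \(a\in\R\) shows that \(g\) is constant,
which is impossible.

The set \(\mathcal G_L\) is translation invariant and compact for locally
uniform convergence. The set of paths with \(w_0=0\) and
\([w]_{(0)}\le L+2K_H\) is compact in \(C[0,1]\). By dominated convergence,
\(\Psi\) is continuous on the product of these sets, so it is bounded below
there by some \(2c_L>0\). Translating \(g\) removes the restriction
\(w_0=0\). Finally, \eqref{eq:kolmogorov} gives
\(\Pp([R^*]_{(j)}\le2K_H)\ge1/2\). Every \(j\) with \([\varphi]_{(j)}\le L\)
therefore contributes at least \(c_L\) to \eqref{eq:sumPsi}.
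\end{proof}

The next lemma is the only place where \eqref{eq:rough} is used. Put
\(q=1/H-1\), so that \(\delta/\tau=\delta^{-q}\).

\begin{lemma}\label{lem:lower}
There are \(c_2,\delta_0\in(0,1)\) with the following property. Let
\(D_0=\delta\le\delta_0\) and \(t=c_1\delta^\kappa\), and suppose that
\begin{equation}\label{eq:calm}
f\text{ is Lipschitz on }[t/2,t]\text{ with constant at most }\delta^{-q}.
\end{equation}
Then \(\Pp(|D_t-\delta|\ge c_2\delta)\ge c_2\).
\end{lemma}

\begin{proof}
\emph{Step 1: rescaled increments of the drift.} We show that there is
\(L\ge1+4K_H\) such that, for all small \(\delta\), all \(x_0\in\R\) and all
\(z\in[1/2,2]\), the function
\[
g(y)=\beta(y+z)-\beta(y),\qquad\text{where }
\beta(y)=\delta^{-\alpha}b(x_0+\delta y),
\]
belongs to \(\mathcal G_L\). Both \(\|g\|_\infty\) and \([g]_\alpha\) are at
most \(2[b]_\alpha\), so only the oscillation needs to be checked.

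Suppose that \(\osc_{[a,a+L]}g<1/L\). With \(p=\lfloor L/2\rfloor\),
\[
\Bigl|\sum_{i=0}^{p-1}g(a+iz)\Bigr|
=|\beta(a+pz)-\beta(a)|\le[b]_\alpha L^\alpha .
\]
Hence \(|g|\le\eta_L:=1/L+[b]_\alpha L^\alpha/p\) on \([a,a+L]\), and
\(\eta_L\to0\) as \(L\to\infty\). Let \(l\le L\). Every point of \([a,a+l]\) is
reached from \([a,a+z]\) in at most \(2l\) steps of length \(z\). If
\(\delta l\le1\), then \eqref{eq:rough} gives
\[
c_bl^\alpha\le\osc_{[a,a+l]}\beta\le4[b]_\alpha+4l\eta_L .
\]
Fix \(l\) with \(c_bl^\alpha>4[b]_\alpha+1\), and then fix \(L\) large. This is
a contradiction for \(\delta\le1/l\).

\emph{Step 2: the variance on one block.} Let \(n\) be a large integer, to be
fixed in Step 3. The constants \(c,C\) below do not depend on \(n\), but
\(\delta_0\) will. Since \(\kappa<1/H\), for small \(\delta\) there is
\(k\ge1\) with \(t_k\in[n\tau,2n\tau)\). Consider \([u,v]\in\Pi_k\) with
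\(u\ge t/2\). On this interval the drift moves each solution by at most
\(\|b\|_\infty t_k\). Therefore
\begin{equation}\label{eq:freeze}
|D_v-D_u-I|\le Ct_k^{1+\alpha}\le Cn^{1+\alpha}\tau\delta^{\alpha/H},
\end{equation}
where
\[
I=\int_u^v\bigl[b(X_u(x)+D_u+Z_r-Z_u)-b(X_u(x)+Z_r-Z_u)\bigr]\,dr .
\]
Rescaling gives
\[
I=\tau\delta^\alpha\int_0^{t_k/\tau}g(\varphi_r+\widetilde R_r)\,dr,
\qquad
\varphi_r=\delta^{-1}\E_u(Z_{u+\tau r}-Z_u),\qquad
\widetilde R_r=\delta^{-1}R^u_{\tau r}.
\]
Here \(g\) is the function from Step 1 with \(x_0=X_u(x)\) and
\(z=D_u/\delta\). The pair \((g,\varphi)\) is \(\F_u\)-measurable, while
\(\widetilde R\) is independent of \(\F_u\) and has the law of \(R\).

By Lemma~\ref{lem:upper}, \(z\in[1/2,2]\) with probability at least \(3/4\). By
\eqref{eq:calm}, on \([0,t_k/\tau]\) the path \(\varphi\) is the sum of a
deterministic \(1\)-Lipschitz function and a centered Gaussian process. The
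latter satisfies the hypothesis of \eqref{eq:kolmogorov}, because conditional
expectation is a contraction in \(L^2\). Thus
\(\Pp([\varphi]_{(j)}\le L)\ge3/4\) for each \(j<n\). Applying
Lemma~\ref{lem:variance} conditionally on \(\F_u\), we get
\[
\|I-\E_uI\|_2^2\ge\tfrac12c_L\,n\tau^2\delta^{2\alpha}.
\]
For fixed \(n\), the error in \eqref{eq:freeze} is \(o(\tau\delta^\alpha)\) as
\(\delta\to0\), because \(H<1\). Hence, for small \(\delta\),
\[
\|D_v-\E_uD_v\|_2^2\ge\tfrac14c_L\,n\tau^2\delta^{2\alpha}.
\]

\emph{Step 3: summation over the blocks.} There are at least \(t/(4n\tau)\)
such blocks, and the terms of \(Y_k\) are orthogonal. By \eqref{eq:scales},
\[
\|Y_k\|_2^2\ge\tfrac1{16}c_L\,t\tau\delta^{2\alpha}
=\tfrac1{16}c_Lc_1\delta^2 .
\]
On the other hand, Lemma~\ref{lem:upper} and \eqref{eq:scales} give
\(\|A_k\|_2\le C\delta n^{\gamma-1/2}\). Since \(\gamma<1/2\), we can fix \(n\)
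so large that \eqref{eq:doob} yields \(\|D_t-\delta\|_2\ge c\delta\). We also
have \(\|D_t-\delta\|_4\le\delta/4\). The Paley--Zygmund inequality, applied to
\((D_t-\delta)^2\), completes the proof.
\end{proof}

We now return to \eqref{eq:sde}. From here on, \(X(x)\) denotes its maximal
solution from \((0,x)\). By Lemma~\ref{lem:unique}, applied conditionally on
\(\F_0\), it is almost surely the only solution from this point.

\begin{lemma}\label{lem:survival}
There are \(t_0\in(0,1)\) and events \(\Omega_T\), \(0<T\le t_0\), which
increase as \(T\) decreases, such that \(\Pp(\Omega_T^c)\le CT\) and
\[
\Pp\bigl(\{X_T(x)\ne X_T(y)\}\cap\Omega_T\bigr)\le C(y-x)\,T^{-1/\kappa}
\qquad\text{for all }x<y.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the influence of the past.} Let \(\eta=q-(1-H)=(1-H)^2/H\), so
that \(0<\eta<1-H\). The random variable
\[
\sup_{0\le s\le1,\ r<s}\
\frac{|W_s-W_r|}{(s-r)^{1/2-\eta}+(s-r)^{1/2+\eta}}
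\]
is almost surely finite. By Fernique's theorem it has moments of all orders.
Differentiating \eqref{eq:past}, we find a random variable \(\Xi\) with moments
of all orders such that, for \(s\in[0,1]\) and \(u\in(0,1]\),
\[
|(f^s)'(u)|\le C\int_{-\infty}^s(s+u-r)^{H-5/2}|W_r-W_s|\,dr
\le\Xi\,u^{H-1-\eta}=\Xi\,u^{-q}.
\]
Put \(\rho=T^{1/\kappa}\) and
\[
\Omega_T=\bigl\{\Xi\le(c_1/2)^q\rho^{-q(1-\kappa)}\bigr\}.
\]
Since \(\kappa<1\), these events increase as \(T\) decreases, and Markov's
inequality gives \(\Pp(\Omega_T^c)\le CT\). On \(\Omega_T\), the path \(f^s\)
satisfies \eqref{eq:calm} for every \(s\in[0,1]\) and every
\(\delta\in(0,\rho]\). We take \(t_0\) so small that \(\rho\le\delta_0\).

\emph{Step 2: a martingale along stopping times.} Let \(D=X(y)-X(x)\) and
\(\sigma_0=0\). Given \(\sigma_i\), put \(\delta_i=D_{\sigma_i}\). We stop if
one of the following occurs:
\begin{enumerate}
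\item[(a)] \(\delta_i>\rho\);
\item[(b)] \(\sigma_i>T/2\);
\item[(c)] \(0<\delta_i\le\rho\), and \(f^{\sigma_i}\) violates \eqref{eq:calm}
with \(\delta=\delta_i\).
\end{enumerate}
Otherwise we set \(\sigma_{i+1}=\sigma_i+c_1\delta_i^\kappa\). Let
\(\nu\le\infty\) be the index at which we stop, and let
\(\sigma_i=\sigma_\nu\) for \(i>\nu\). Each step has length at most
\(c_1\rho^\kappa\le T/2\). Hence the \(\sigma_i\) are stopping times bounded by
\(T\).

The sequence \(M_i=\E[D_T\mid\F_{\sigma_i}]\) is a nonnegative martingale, and
Lemma~\ref{lem:mean} gives \(|M_i-\delta_i|\le CT^\gamma\delta_i\). After
decreasing \(t_0\), we may assume that \(\delta_i/2\le M_i\le2\delta_i\) and
that
\[
|\delta_{i+1}-\delta_i|\ge c_2\delta_i
\quad\Longrightarrow\quad
|M_{i+1}-M_i|\ge\tfrac12c_2M_i .
\]
By Lemma~\ref{lem:lower}, on \(\{i<\nu,\ \delta_i>0\}\) the event on the right
has conditional probability at least \(c_2\) given \(\F_{\sigma_i}\). Since
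\(0<\kappa<1\), strict concavity gives
\[
z^\kappa\le1+\kappa(z-1)-c\,\mathbf 1_{\{|z-1|\ge c_2/2\}},\qquad z\ge0 .
\]
Apply this with \(z=M_{i+1}/M_i\), and put
\(a_i=M_i^\kappa\mathbf 1_{\{i<\nu\}}\). We obtain
\(\E[a_{i+1}\mid\F_{\sigma_i}]\le(1-c)a_i\) for some \(c\in(0,1)\). The same
inequality is trivial on \(\{\delta_i=0\}\) and on \(\{i\ge\nu\}\).
Consequently,
\begin{equation}\label{eq:potential}
\E\Bigl[\sum_{j\ge i}a_j\Bigm|\F_{\sigma_i}\Bigr]
\le Ca_i\le C\,\E\Bigl[\sup_ja_j\Bigm|\F_{\sigma_i}\Bigr].
\end{equation}

We use the Garsia--Neveu inequality \cite[Chapter~VI]{DM}. It states that if
\((a_i)\) is nonnegative and adapted to a filtration \((\mathcal A_i)\), and
\(\E[\sum_{j\ge i}a_j\mid\mathcal A_i]\le\E[G\mid\mathcal A_i]\) for all \(i\),
then \(\|\sum_ja_j\|_p\le p\|G\|_p\) for every \(p\ge1\). Take
\(p=2/\kappa\). Since \(M_i\le2\rho\) for \(i<\nu\), \eqref{eq:potential} and
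Doob's maximal inequality give
\begin{equation}\label{eq:garsia}
\E\Bigl(\sum_ja_j\Bigr)^{2/\kappa}
\le C\,\E\sup_{i<\nu}M_i^2
\le C\int_0^{2\rho}z\,\Pp\Bigl(\sup_iM_i>z\Bigr)\,dz
\le C\rho D_0 .
\end{equation}

\emph{Step 3: the probability of survival.} If \(\nu=\infty\), then
\(\sigma_i\) increases to a limit \(\sigma_\infty\le T/2\). The step lengths
tend to zero, so \(\delta_i\to0\). Thus \(D_{\sigma_\infty}=0\), and \(D_T=0\)
by \eqref{eq:glue}. Alternative (c) cannot occur on \(\Omega_T\). Hence, on
\(\{D_T>0\}\cap\Omega_T\), we stop because of (a) or (b).

The probability of stopping because of (a) is at most
\(\Pp(\sup_iM_i>\rho/2)\le4D_0/\rho\). Furthermore,
\(\sigma_\nu=c_1\sum_{i<\nu}\delta_i^\kappa\le\sum_ia_i\). By
\eqref{eq:garsia}, the probability of stopping because of (b) is at most
\(C\rho D_0T^{-2/\kappa}=CD_0/\rho\). This proves the lemma.
\end{proof}

It remains to pass from pairs of initial points to all initial points and all
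initial times.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Call \(\Sigma\subset\R\) a \emph{cutting set for \((s,t)\)} if it is locally
finite and all solutions that start at time \(s\) in the same component of
\(\R\setminus\Sigma\) coincide on \([t,\infty)\).

\emph{Step 1: it suffices to find cutting sets.} Let \(\Sigma\) be a cutting
set for \((s,t)\). Clearly \(S_{s,t}\subset\Sigma\). Let
\(x\in\Sigma\setminus S_{s,t}\), and let \(a^-\) and \(a^+\) be the common
trajectories on \([t,\infty)\) of the two components adjacent to \(x\). Letting
the initial point tend to \(x\) and using the Arzel\`a--Ascoli theorem, we find
solutions from \((s,x)\) that equal \(a^-\) and \(a^+\), respectively, on
\([t,\infty)\). Since \(x\notin S_{s,t}\), every solution from \((s,x)\) takes
the value \(a^-(t)=a^+(t)\) at time \(t\). Every solution from \((t,a^-(t))\)
continues a solution from the left component, and hence equals \(a^-\). We may
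therefore remove \(x\) from \(\Sigma\). It follows that \(S_{s,t}\) is itself a
cutting set, which is (i).

Suppose that (i) holds for all \(t>s\). The set in (ii) is
\(\bigcup_{t>s}S_{s,t}\). By (i), the sets \(S_{s,t}\) are locally finite and
decrease in \(t\), so their union is countable. The distance between two
solutions changes at speed at most \(2\|b\|_\infty\). Hence the components of
\(\R\setminus S_{s,t}\) have length at most \(2\|b\|_\infty(t-s)\), and the
union is dense. This is (ii).

\emph{Step 2: rational initial times.} Almost surely, the solution from
\((0,y)\) is unique for every dyadic rational \(y\). For \(j\in\mathbb Z\), let
\(K_T^{j,m}\) be the number of dyadic intervals \([y,y']\subset[j,j+1]\) of
length \(2^{-m}\) with \(X_T(y)\ne X_T(y')\). This number is nondecreasing in
\(m\); denote its limit by \(K_T^j\). By Lemma~\ref{lem:survival} and monotone
convergence,
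\begin{equation}\label{eq:count}
\E\bigl[K_T^j\,\mathbf 1_{\Omega_T}\bigr]\le CT^{-1/\kappa}.
\end{equation}
Thus, almost surely, \(K_T^j<\infty\) for all \(j\) and all sufficiently small
rational \(T>0\).

For such a \(T\), let \(\Sigma\) be the set of points having no neighborhood in
which \(X_T(\cdot)\) is constant on the dyadic rationals. It has at most
\(K_T^j\) points in \((j,j+1)\), so it is locally finite. On each component of
its complement, \(X_T(\cdot)\) is constant on the dyadic rationals. By
\eqref{eq:glue}, a solution that starts between two dyadic rationals \(y<y'\)
stays between \(X(y)\) and \(X(y')\), and these two remain equal once they have
met. Hence \(\Sigma\) is a cutting set for \((0,t)\) whenever \(t\ge T\).

By Step 1 and the stationarity of the increments of \(B^H\), almost surely (i)
holds for all rational \(s\ge0\) and all \(t>s\).

\emph{Step 3: all initial times.} For fixed \(t'\), the process
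\((B^H_{t'-u}-B^H_{t'})_{0\le u\le t'}\) is a fractional Brownian motion. Apply
Lemma~\ref{lem:unique} with the drift \(-b\). It shows that, almost surely, the
backward solution from every rational point \((t',y)\) is unique on
\([0,t']\).

Given \(s<t\), choose rationals \(s<s'<t'<t\). For each \(z\in S_{s',t'}\),
choose two solutions from \((s',z)\) that differ at time \(t'\), and a rational
\(y\) strictly between their values at that time. Let \(\widehat X^z\) be the
backward solution from \((t',y)\). It meets one of the two solutions at some
time in \([s',t']\). By backward uniqueness it follows that solution down to
time \(s'\), so \(\widehat X^z_{s'}=z\).

The set \(\Sigma=\{\widehat X^z_s:z\in S_{s',t'}\}\) is locally finite, because
\(\widehat X^z_s-z\) is bounded uniformly in \(z\). Again by backward
uniqueness, a solution that starts at time \(s\) outside \(\Sigma\) meets none
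of the curves \(\widehat X^z\) on \([s,s']\). Therefore all solutions from one
component of \(\R\setminus\Sigma\) lie, at time \(s'\), in one component of
\(\R\setminus S_{s',t'}\). They coincide on \([t',\infty)\), so \(\Sigma\) is a
cutting set for \((s,t)\). This proves (i) and (ii).

\emph{Step 4: counting.} Almost surely, \(S_{0,t}\) contains no dyadic
rational. By (i) and \eqref{eq:glue}, a dyadic interval \([y,y']\) meets
\(S_{0,t}\) if and only if \(X_t(y)\ne X_t(y')\). Hence \(N_t=K_t^0\). For
\(t\le t_0\) and \(1\le\lambda\le t^{-1/\kappa}\), \eqref{eq:count} gives
\[
\Pp(N_t>\lambda t^{-1/\kappa})\le Ct+C\lambda^{-1}\le C\lambda^{-\kappa}.
\]

For the lower bound, choose \(\delta=2^{-m}\) in
\((\lambda t^{1/\kappa}/4,\lambda t^{1/\kappa}/2]\). After enlarging \(C\), we
may assume that \(\lambda\) is so large that \(t\le c_1\delta^\kappa\). By
Lemma~\ref{lem:upper}, a given interval of length \(\delta\) has collapsed by
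time \(t\) with probability at most
\(Ct/\delta^\kappa\le C\lambda^{-\kappa}\). By Markov's inequality, with
probability at least \(1-C\lambda^{-\kappa}\) at most half of the dyadic
intervals of length \(\delta\) in \([0,1]\) have collapsed. On that event,
\[
N_t\ge\frac1{2\delta}\ge\lambda^{-1}t^{-1/\kappa}.
\]
This proves the probability bound in (iii). The almost sure limit follows from
the Borel--Cantelli lemma, applied with \(t=2^{-k}\) and
\(\lambda=k^{2/\kappa}\), and from the monotonicity of \(N_t\).
\end{proof}

We finish with the genericity of \eqref{eq:rough} and the two corollaries.

\begin{lemma}\label{lem:generic}
For every \(\alpha\in(0,1)\), the set \(\mathcal R^\alpha\) is open and dense
in \(\mathcal C^\alpha\) and contains the Takagi function.
\end{lemma}

\begin{proof}
Openness follows from
\(\osc_I(b+\beta)\ge(c_b-[\beta]_\alpha)|I|^\alpha\).

For a dyadic interval \(I=[l,r]\) with \(|I|\le1\) and midpoint \(m\), put
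\(d_I(b)=b(m)-\frac12(b(l)+b(r))\). Let \(e_I\) be the tent function of height
one supported on \(I\). Then \(d_I(e_J)=\mathbf 1_{\{I=J\}}\). For any choice
of signs, the function
\[
\beta=\sum_I\pm|I|^\alpha e_I
\]
belongs to \(\mathcal C^\alpha\). Indeed, the sum over the intervals of length
\(2^{-k}\) is bounded by \(2^{-k\alpha}\) and has Lipschitz constant
\(2^{1+k(1-\alpha)}\).

Given \(b\in\mathcal C^\alpha\), let the sign at \(I\) be that of \(d_I(b)\),
taking \(+\) if \(d_I(b)=0\). For every \(\varepsilon>0\),
\[
\osc_I(b+\varepsilon\beta)\ge|d_I(b+\varepsilon\beta)|
\ge\varepsilon|I|^\alpha .
\]
Every interval contains a dyadic interval of at least a quarter of its length.
Hence \(b+\varepsilon\beta\in\mathcal R^\alpha\), which proves density. The
choice \(b=0\), \(\varepsilon=1/2\) gives the Takagi function.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
For a bounded \(\alpha\)-H\"older drift with \(\alpha>1-1/(2H)\), it is proved
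in \cite{GG} that, almost surely, the solution is unique for all initial points
and the solutions form a flow of diffeomorphisms. Thus (a) implies (b) and (c).
If \(\alpha<1-1/(2H)\), take \(\beta\in\mathcal R^\alpha\) and
\(b(x)=(\beta(x_1),\dots,\beta(x_d))\). The coordinates decouple. Then (b)
fails by Theorem~\ref{thm:main}(ii), and (c) fails by
Theorem~\ref{thm:main}(i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:continuity}]
Fix a path of \(B^H\) for which (i) and (ii) of Theorem~\ref{thm:main} hold.
The images of \(\mu_0\) under the maps \(X_t(\cdot)\) form a solution of
\eqref{eq:continuity}.

For the converse we use the superposition principle
\cite[Theorem~8.2.1]{AGS}. It states that a weakly continuous
probability-valued solution of a continuity equation with bounded Borel
velocity is, on each bounded time interval, the family of time marginals of a
probability measure on integral curves. By (ii), the integral curve is unique
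outside a countable set of initial points, and this set is \(\mu_0\)-null.
Hence the solution is unique. By (i), the map \(X_t(\cdot)\) takes finitely
many values on the support of \(\mu_0\) for every \(t>0\).
\end{proof}

\end{document}
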